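\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\disp}{\mathrm{disp}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\cI}{\mathcal{I}}

\begin{document}

\title{The distortion elements of the diffeomorphism group of a closed manifold of high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed connected manifold of dimension at least $5$, or the sphere $\mathbb{S}^4$. We prove that an element of $\Diff_0^\infty(M)$ is distorted if and only if the derivatives of its positive and negative iterates grow subexponentially and their displacement in the universal cover grows sublinearly. When $\pi_1(M)$ is finite, the distortion elements are thus exactly the diffeomorphisms all of whose Lyapunov exponents vanish. On these manifolds, this replaces the recurrence hypothesis of Avila and Militon by a necessary and sufficient condition.
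\end{abstract}

\section{Statement of the results}

Franks and Handel \cite{FH} showed that distorted diffeomorphisms of surfaces have very restricted dynamics, and asked whether rotations are distorted. Calegari and Freedman \cite{CF} proved that they are, in class $C^1$ on the circle and in class $C^\infty$ on the $2$-sphere. Avila \cite{Av}, for the circle, and Militon \cite{M1}, for every closed manifold, then proved that a smooth diffeomorphism isotopic to the identity is distorted as soon as it is \emph{recurrent}, that is, as soon as its iterates accumulate on the identity in the $C^\infty$ topology.

In dimension $1$, Eynard-Bontemps and Militon \cite{EM} have since shown that a smooth circle diffeomorphism with a periodic orbit is distorted if and only if its asymptotic variation vanishes, and if and only if its conjugates accumulate on an isometry. They use the fact that a diffeomorphism whose conjugates accumulate on a distorted element is distorted, and they extend this strategy to higher dimensions. For homeomorphisms of surfaces, Militon \cite{M2} related distortion to displacement in the universal cover. To our knowledge, the smooth distortion elements had not been characterized on any closed manifold of dimension greater than $1$.

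We give such a characterization on every closed manifold of dimension at least $5$, and on some manifolds of dimension $4$: the two elementary obstructions to distortion are the only ones.

\section{Results}

Let $M$ be a closed connected Riemannian manifold of dimension $d$, and let $\Diff_0^r(M)$ be the group of its $C^r$ diffeomorphisms isotopic to the identity.

\begin{definition}
An element $g$ of a group is \emph{distorted} if it lies in a subgroup generated by a finite set $S$ for which the word length satisfies $l_S(g^n)=o(n)$. By subadditivity, it is enough to check this along a subsequence.
\end{definition}

\begin{definition}
An isotopy from $\Id$ to $g\in\Diff_0^1(M)$ determines a lift $\tilde g$ to the universal cover. Let $\disp(g)$ be the infimum of $\sup_x\dist(x,\tilde g(x))$ over all these isotopies. Set
$$\chi(f)=\lim_{n\to\infty}\frac{\log\max(\|Df^n\|_\infty,\|Df^{-n}\|_\infty)}{n},\qquad
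\rho(f)=\lim_{n\to\infty}\frac{\disp(f^n)}{n}.$$
\end{definition}

Both limits exist by subadditivity. One has $\chi(f)=0$ if and only if all Lyapunov exponents of all invariant probability measures vanish (see \cite{Sc}). If $\pi_1(M)$ is finite, then $\rho$ is identically zero. On a torus, $\rho(f)=0$ means that the rotation set of $f$ is a single point.

\begin{theorem}\label{t1}
Suppose that $d\geq5$, or that $d=4$ and $M$ has a Morse function with no critical point of index $2$. For $f\in\Diff_0^\infty(M)$, the following are equivalent:
\begin{enumerate}
\item $f$ is distorted in $\Diff_0^\infty(M)$;
\item $f$ is distorted in $\Diff_0^1(M)$;
\item $\chi(f)=\rho(f)=0$.
\end{enumerate}
\end{theorem}

A recurrent element satisfies the third condition, even if it is recurrent only in the $C^1$ topology. Navas asked whether distortion depends on the regularity of the ambient group (see \cite{Na} and \cite{EN}). For smooth elements of these groups, Theorem \ref{t1} shows that it is the same in all regularities from $C^1$ to $C^\infty$.

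For diffeomorphisms with small support, no hypothesis on the $4$-manifold is needed.

\begin{theorem}\label{t2}
Suppose that $d\geq4$ and that $f\in\Diff_0^\infty(M)$ is joined to the identity by an isotopy supported in a smoothly embedded closed ball. Then $f$ is distorted in $\Diff_0^\infty(M)$ if and only if $\chi(f)=0$.
\end{theorem}

For example, consider in a chart $\mathbb{C}\times\R^{d-2}$ the twist
$$(z,w)\mapsto(e^{i\alpha(|z|^2+|w|^2)}z,w),$$
where $\alpha$ has compact support and $\alpha(0)\notin2\pi\Z$. The derivatives of its iterates grow linearly, so it is distorted and is not recurrent. Its conjugates do not accumulate on an isometry either. Such an isometry would have one fixed point with derivative $\Id$ and another with eigenvalue $e^{i\alpha(0)}$.

Both theorems fail for $d=2$, where this twist is undistorted on every closed oriented surface \cite{FH}, and for $d=1$, because of the asymptotic variation \cite{Na,EM}. We do not settle the case $d=3$, nor Theorem \ref{t1} for the remaining $4$-manifolds.

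\section{Proof of the theorems}

From now on $d\geq4$. Every object depends on an integer $n$, which we omit, unless it is called \emph{fixed}. Statements are meant for large $n$, and \emph{bounded} means bounded independently of $n$. A \emph{chart} is a fixed identification of an open subset of $M$ with $\R^d$. The time-$t$ map of a vector field $X$ is written $X^t$. Isotopies are smooth, are parametrized by $[0,1]$ and start at $\Id$.

\begin{definition}
A number $L>0$ is \emph{tempered} if $|\log L|=o(n)$. A smooth map is \emph{tempered} if each of its $C^s$ norms is at most a tempered number. For a diffeomorphism, or an isotopy seen as a map on $M\times[0,1]$, we ask the same of the inverse. A \emph{tempered embedding} is a tempered map $e$ such that $\dist(e(a),e(b))\geq\dist(a,b)/L$ with $L$ tempered. For families, all bounds are required to be uniform.
\end{definition}

These notions are stable under composition. By the inverse function theorem, the inverse of a tempered embedding of codimension $0$ is tempered. Given countably many tempered numbers $L_j$, a diagonal argument gives a tempered $\epsilon$ such that $\epsilon L_j\to0$ for every $j$. We call $\epsilon$ \emph{very small} if it is chosen in this way with respect to all the bounds coming from the objects introduced before it, including their products and powers. The letter $L$ stands for any such bound.

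\begin{definition}
An element $g\in\Diff_0^\infty(M)$ is \emph{short} if it is tempered and has the following property. For every fixed sequence $(\Omega_j)_{j\geq1}$ of $C^\infty$ neighbourhoods of $\Id$, there is a fixed $p$ such that $g$ is a word of length $o(n)$ in some elements $h_1\in\Omega_1,\dots,h_p\in\Omega_p$, which may depend on $n$.
\end{definition}

We will constantly use three facts.
\begin{itemize}
\item[(S1)] Short elements form a group. For the second factor of a product, use the neighbourhoods $\Omega_{p+1},\Omega_{p+2},\dots$
\item[(S2)] If $g\to\Id$ in $C^\infty$, then $g$ is short. More generally, a tempered $g$ is short if, for each fixed $r$, it is a word of bounded length in short elements and in one element that tends to $\Id$ in $C^r$. Indeed, $\Omega_1$ contains a $C^r$ neighbourhood of $\Id$ for some $r$.
\item[(S3)] If $X$ is a fixed vector field and $W=o(n)$, then $X^W$ is short: it is a power, with exponent $o(n)$, of an element of $\Omega_1$. Since $\Diff_0^\infty(M)$ is simple \cite{Th}, it is generated by flows, so its fixed elements are short.
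\end{itemize}

\begin{definition}
For continuous maps $\varphi,\psi:Z\to M$, write $\varphi\approx\psi$ if they are joined by a homotopy $Z\times[0,W]\to M$ that is $1$-Lipschitz in the second variable, with $W=o(n)$. An isotopy $(g_t)$ is \emph{admissible} if it is tempered and the maps $(x,t)\mapsto g_t(x)$ and $(x,t)\mapsto x$ are related by $\approx$.
\end{definition}

The relation $\approx$ is an equivalence relation and is preserved by precomposition. Hence admissible isotopies form a group under pointwise composition. This group is invariant under conjugation by the elements in (S3), since these are $\approx\Id$. We also have:
\begin{itemize}
\item[(N)] Let $e_t:C\to M$ be a continuous family of embeddings of a fixed compact convex body of $\R^d$, such that $(a,t)\mapsto e_t(a)$ is $\approx$ a constant. Let $k_t$ be a continuous family of diffeomorphisms supported in a fixed compact subset of the interior of $C$. Then $(x,t)\mapsto e_tk_te_t^{-1}(x)$, extended by the identity, is $\approx$ the map $(x,t)\mapsto x$.
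\end{itemize}
To see this, go from $e_t(a)$ to the constant and then back to $e_t(k_ta)$. Near $\partial C$ this is a path followed by its reverse, which we retract to a constant path as $a$ approaches $\partial C$. In particular, a tempered isotopy supported in a fixed ball is admissible.

The theorems follow from four lemmas.

\begin{lemma}\label{l1}
If $f$ is fixed and $f^n$ is short, then $f$ is distorted in $\Diff_0^\infty(M)$.
\end{lemma}

\begin{lemma}\label{l2}
Let $f\in\Diff_0^\infty(M)$ be fixed. If $\chi(f)=0$, the family $(f^j)_{|j|\leq n}$ is tempered. If also $\rho(f)=0$, then $f^n$ is the endpoint of an admissible isotopy.
\end{lemma}

\begin{lemma}\label{l3}
Let $Y\times\R$ be a fixed open subset of $M$, where $Y$ is a closed hypersurface. The endpoint of an admissible isotopy supported in a fixed compact subset of $Y\times\R$ is short. In particular, the endpoint of a tempered isotopy supported in a fixed ball is short.
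\end{lemma}

\begin{lemma}\label{l4}
If $M$ is as in Theorem \ref{t1}, the endpoint of every admissible isotopy is short.
\end{lemma}

\begin{proof}[Proof of the theorems]
The functions $\disp(g)$ and $\log\max(\|Dg\|_\infty,\|Dg^{-1}\|_\infty)$ are symmetric and subadditive on $\Diff_0^1(M)$. On a finitely generated subgroup they are therefore at most a constant times the word length. This gives $1\Rightarrow2\Rightarrow3$ on any $M$. Lemmas \ref{l2}, \ref{l4} and \ref{l1} give $3\Rightarrow1$.

For Theorem \ref{t2}, let $(f_t)$ be an isotopy to $f$ that is supported in the ball and stationary near its ends. If $\chi(f)=0$, the concatenation of the paths $f_tf^j$, $0\leq j<n$, is a tempered isotopy to $f^n$ supported in the ball. Lemmas \ref{l3} and \ref{l1} apply.
\end{proof}

\section{Proof of Lemmas \ref{l1} and \ref{l2}}

\begin{proof}[Proof of Lemma \ref{l1}]
We use Lemma 1 of \cite{M1}, which extends a construction of Avila. It provides fixed sequences of positive numbers $(\epsilon_j)$ and $(k_j)$ with the following property: if $d_{C^\infty}(h_j,\Id)<\epsilon_j$ for all $j$, then there is a finite set $S\subset\Diff_0^\infty(M)$ with $l_S(h_j)\leq k_j$ for all $j$.

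We choose the $h_j$ in stages. Suppose that at stage $i$ the elements of index at most $J$ have been chosen. Apply the definition of shortness to the balls of radii $\epsilon_{J+1},\epsilon_{J+2},\dots$ It gives $p$ and, for a large enough $n_i\geq i$, elements $h_{J+1},\dots,h_{J+p}$ of these balls in which $f^{n_i}$ is a word of length at most $n_i/(i\max_{j\leq J+p}k_j)$. The resulting set $S$ satisfies $l_{S\cup\{f\}}(f^{n_i})\leq n_i/i$ for all $i$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l2}]
The first derivatives are bounded by a tempered number, by hypothesis. In charts along an orbit, for $s\geq2$, we have $D^sf^{j+1}=Df\cdot D^sf^j+R_j$, where $R_j$ is a polynomial with bounded coefficients in the derivatives of $f^j$ of order less than $s$. Thus $D^sf^j=\sum_{i<j}Df^{j-1-i}\cdot R_i$. Induction on $s$, for $f$ and for $f^{-1}$, proves the first assertion.

Now fix $k$, put $F=f^k$ and write $n=mk+l$ with $0\leq l<k$. Fix an isotopy $(F_t)$ to $F$ whose lift ends at a map of displacement at most $\disp(F)+1$. Concatenate the paths $F_tF^j$, $0\leq j<m$, and then a fixed isotopy to $f^l$ composed with $F^m$, pausing after each piece. This is a tempered isotopy to $f^n$. We show that its tracks can be shortened continuously.

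Let $c(x)$ be the path $t\mapsto F_t(x)$. There are finitely many small closed balls $B_i$, whose interiors cover $M$, such that over $B_i$ the family $c$ is smoothly homotopic, with fixed endpoints, to a family of paths of speed at most $\disp(F)+2$. Let $C_k$ bound the speed of all paths in these homotopies and of the tracks of the isotopies to the $f^l$. Take smooth functions $u_i$, supported in the interior of $B_i$, such that the sets $\{u_i>2\}$ cover $M$.

A smooth image of $M$ in $\R^{d+1}$ has measure zero. So we can choose levels $\ell_{ij}\in(1,2)$, $0\leq j<m$, such that no point $x$ satisfies more than $d$ of the equations $u_i(F^jx)=\ell_{ij}$. By compactness, the same holds for the inequalities $|u_i(F^jx)-\ell_{ij}|\leq\delta$, for some $\delta>0$. For a given $j$, the open sets
$$\{u_i>\ell_{ij}\}\cap\bigcap_{i'<i}\{u_{i'}<\ell_{i'j}\}\subset B_i$$
are disjoint, and they cover the compact set $K_j=\bigcap_i\{|u_i-\ell_{ij}|\geq\delta\}$. On the $i$-th set, apply the $i$-th homotopy with a cut-off equal to $1$ on the part of $K_j$ it contains. This deforms $c$ to a family $c_j$, of speed at most $C_k$ everywhere and at most $\disp(F)+2$ on $K_j$. For every $x$, we have $F^jx\in K_j$ for all but $d$ values of $j$.

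During the $j$-th piece of the isotopy, join $x$ to its current image by the paths $c_0(x),\dots,c_{j-1}(F^{j-1}x)$, followed by the current part of the track. During the next pause, deform $c(F^jx)$ to $c_j(F^jx)$. Give each of these paths a duration equal to its maximal speed. We obtain a continuous family of $1$-Lipschitz paths, of duration at most
$$\frac nk\,(\disp(f^k)+2)+(d+1)C_k.$$
Finally, let $k$ tend to infinity with $n$, so slowly that the isotopy stays tempered and $C_k=o(n)$. Since $\rho(f)=0$, the isotopy is admissible.
\end{proof}

\section{Proof of Lemmas \ref{l3} and \ref{l4}}

Fix a diffeomorphism $u:(-2,2)\to\R$ equal to the identity on $[-1,1]$ and to $\pm\exp\exp(1/(2-|z|))$ near $\pm2$. The fields $V=\partial_z/u'$ and $E=uV$ extend by zero to smooth fields on $\R$; this is the flattening trick of Muller and Tsuboi. We have $V=\partial_z$ on $[-1,1]$ and
\begin{equation}\label{bs}
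E^wV^tE^{-w}=V^{e^wt}.
\end{equation}
For a function $\varphi$ of $y\in\R^{d-1}$, put $T_\varphi(y,z)=(y,V^{\varphi(y)}(z))$.

We need two more lemmas, proved in the following sections. The first is the central point of the paper: a conjugate of $T_\varphi$ is short even when the conjugating map is not known to be short.

\begin{lemma}\label{l5}
Let $B\subset\R^{d-1}$ be a fixed compact convex body and $\varphi$ a fixed smooth function supported in its interior. Let $e:B\times[-5,5]\to M$ be a tempered embedding that is $\approx$ a constant. Then $eT_\varphi e^{-1}$, extended by the identity, is short.
\end{lemma}

\begin{lemma}\label{l6}
Let $U\subset M$ be a fixed compact set. Let $D^k\times\R^q\subset M$, with $q=d-k\geq3$, be a fixed embedded product that meets $U$ exactly in $\partial D^k\times\R^q$. Let $(g_t)$ be admissible and equal to the identity on a fixed neighbourhood of $U$. Then there is an admissible isotopy $(g'_t)$, equal to the identity on a fixed neighbourhood of $U\cup(D^k\times D^q)$, such that $g_1$ is short if $g_1'$ is.
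\end{lemma}

The proof of Lemma \ref{l3} uses Lemma \ref{l5}, and that of Lemma \ref{l6} uses Lemmas \ref{l3} and \ref{l5}. The commutator identities below, and the splitting of $M$ by handles, come from the work of Burago, Ivanov and Polterovich \cite{BIP} and of Tsuboi \cite{Ts} on uniform perfectness.

We also use local perfectness, in the form obtained from fragmentation and the statement for a cube in the appendix of \cite{M1}, after Haller and Teichmann \cite{HT}. Let $K$ be a compact subset of an open set $O\subset M$. There is an $m$ such that, for each neighbourhood $\Omega$ of $\Id$, every diffeomorphism supported in $K$ and $C^\infty$-close enough to $\Id$ is a product of $m$ commutators of elements of $\Omega$ supported in $O$.

\begin{proof}[Proof of Lemma \ref{l3}]
Rescale $\R$ so that the isotopy $(g_t)$ is supported in $Y\times[-\frac18,\frac18]$. Let $\mathcal G$ be the group of tempered diffeomorphisms $F\approx\Id$ supported in $A=Y\times[-\frac14,\frac14]$.

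The map $\tau=\Id_Y\times V^1$ displaces $A$ from itself. A fixed partition of unity on $Y$ writes $\tau$ as a product of maps $T_\varphi$. By Lemma \ref{l5}, $F\tau F^{-1}$ is short for every $F\in\mathcal G$. For $F,F'\in\mathcal G$, the map $\tau F^{-1}\tau^{-1}$ commutes with $F$ and $F'$, so
$$[F,F']=[[F,\tau],F']=(F\tau F^{-1})\,\tau^{-1}\,(F'\tau F'^{-1})\,(F'F)\tau^{-1}(F'F)^{-1}.$$
Thus commutators of elements of $\mathcal G$ are short.

Choose an integer $N$ with $1/N$ very small. Let $\kappa$ be a flow map as in (S3) that equals $(y,z)\mapsto(y,z/(10N))$ on $A$. Let $\sigma\in\mathcal G$ be a flow map that translates $z$ by $1/(10N)$ on $Y\times[-\frac16,\frac16]$. The maps $\iota_j=\sigma^j\kappa$, $0\leq j\leq N$, send $A$ onto disjoint sets. For diffeomorphisms $x_j$ supported in $A$, write $(x_0,\dots,x_N)=\prod_j\iota_jx_j\iota_j^{-1}$. Put
$$F=(g_{1/N},g_{2/N},\dots,g_1,\Id),\qquad s_j=g_{j/N}\,g_{(j-1)/N}^{-1}.$$
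Then $[F,\sigma]=(s_1,\dots,s_N,g_1^{-1})$.

We check that $F\approx\Id$, so that $F\in\mathcal G$. Let $H(x,t)$ be the path from $x$ to $g_t(x)$ given by admissibility. To join $\iota_jx$ to $\iota_jg_tx$, go vertically to $x$, follow $H(x,0)$ backwards, follow $H(x,t)$, and go vertically to $\iota_jg_tx$. Where $\frac18\leq|z|\leq\frac14$ this is a loop for every $t$. As $|z|$ increases, first decrease $t$ to $0$. The loop is then a path followed by its reverse, and we retract it. The resulting paths have duration $o(n)$ and extend by constant paths outside the sets $\iota_jA$.

The $s_j$ tend to $\Id$ in $C^\infty$, uniformly in $j$. By local perfectness, each is a product of $m$ commutators of elements supported in $A$ that also tend uniformly to $\Id$. Tuples of such elements are tempered and $C^0$-close to $\Id$, so they lie in $\mathcal G$. Hence $(s_1,\dots,s_N,\Id)$ is short. So is $[F,\sigma]$, and therefore so is $\iota_Ng_1\iota_N^{-1}$. Since $\iota_N$ is short by (S3), so is $g_1$.

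The last assertion follows from (N), because every ball lies in a collar of some embedded sphere.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l4}]
Take a self-indexing Morse function, with no critical point of index $2$ if $d=4$. Apply Lemma \ref{l6} successively to the handles of index at most $d-3$, conjugating by fixed diffeomorphisms to round corners. We are left with an admissible isotopy supported in a fixed compact subset of the interior of the union $N$ of the other handles.

Seen from the top, these handles have index at most $2$ if $d\geq5$, and at most $1$ if $d=4$. The gradient flow therefore compresses $N$ into any neighbourhood of a compact set $K$ that is a finite union of submanifolds of dimension less than $d/2$. It also identifies $\mathrm{int}(N)\setminus K$ with $\partial N\times\R$. By general position, a small isotopy moves $K$, and hence a neighbourhood of $K$, off $K$. So a fixed element of $\Diff_0^\infty(M)$ sends $N$ into $\partial N\times\R$. Conjugate by it and apply Lemma \ref{l3}.
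\end{proof}

\section{Proof of Lemma \ref{l6}}

We will reproduce the motion of the core $D^k\times\{0\}$ by a bounded number of maps given by Lemma \ref{l5}. The trace of the core crosses itself, so the pushes must be made in a suitable order. That a bounded number suffices in codimension at least $3$ is the principle behind Zeeman's sunny collapsing \cite{Ze}. We need a version with tempered bounds.

Write $(x,y)$ for the coordinates of $D^k\times\R^q$. Fix $r_1<r_2<r_3<r_4<1$ such that $g_t=\Id$ on $\{|x|\geq r_1,\ |y|\leq4\}$. Put $\Delta=\{|x|\leq r_3\}$. Fix $\beta:D^k\to[0,1]$, equal to $1$ for $|x|\leq r_2$ and supported in the interior of $\Delta$. If $k=0$, then $\Delta$ is a point and $\beta=1$. Make $g_t$ stationary near $t=0$ and $t=1$, and extend it to $t\in\R$. Fix a smooth function $\varpi\geq0$, supported in $(-1,1)$, whose integer translates sum to $1$.

\paragraph{Step 1: an immersed trace.}
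Let $p_0(s)=\frac1{10}(\cos\omega s-1,\sin\omega s,0,\dots,0)\in\R^q$, with $1/\omega$ very small. Let $\nu(s):\R^{q-1}\to p_0'(s)^\perp$ be the isometry given by the radial direction of this circle and the last $q-2$ axes. For a curve $p$ close to $p_0$, put
$$\Psi(x,w,s)=g_s(x,p(s)+\nu(s)w),\qquad\Phi(x,s)=\Psi(x,0,s).$$
First take $p=p_0$. The speed $\omega/10$ dominates that of the isotopy, so $D\Psi$ is invertible along $w=0$, with a tempered bound on its inverse. Moreover, each $\Phi(\cdot,s)$ is a tempered embedding. Hence, for $\sigma$ very small,
\begin{equation}\label{loc}
\Psi\text{ is a tempered embedding on each set }\{|w|\leq\sigma,\ |s-s_0|\leq2\sigma\}.
\end{equation}
Choose $\kappa$ very small. Then (\ref{loc}) still holds, uniformly, for all the curves
$$p(s)=p_0(s)+\kappa\sum_{1\leq l\leq40/\sigma}\varpi(10s/\sigma-l)\,v_l,\qquad v_l\in D^q.$$
They satisfy $p(0)=0$ and $|p|\leq\frac14$.

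\paragraph{Step 2: chains of crossings have bounded length.}
Choose $\delta$ very small. For $a=(x,s)$ and $b=(x',s')$ in $D^k\times[0,2]$, write
\begin{align*}
a\to b&\quad\text{if }s'\geq s+\sigma\text{ and }\dist(\Phi(a),\Phi(b))\leq\delta,\\
a\preceq b&\quad\text{if }|x-x'|\leq3\delta\text{ and }s\leq s'+3\delta.
\end{align*}
Let $S_0=D^k\times[0,2]$. Let $S_{j+1}$ be the set of points $c$ such that $a\preceq a'\to b\preceq c$ for some $a\in S_j$ and some $a',b$. These sets are compact, decreasing in $j$, and stable under increasing $s$. We claim that the $v_l$ can be chosen so that $S_{k+1}=\emptyset$.

Suppose that $S_{k+1}\neq\emptyset$. Rounding to $\delta$-nets of $D^k$ and $[0,2]$, we find net points $x_0,\dots,x_{k+1}$ and $s_i,s_i'$, $1\leq i\leq k+1$, such that
$$s_i'\geq s_i+\sigma-2\delta,\qquad s_{i+1}\geq s_i'-8\delta,\qquad
\dist(\Phi(x_{i-1},s_i),\Phi(x_i,s_i'))\leq L\delta.$$
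Take the $v_l$ independent and uniformly distributed, and count these chains. There are at most $L\delta^{-k}$ choices of $x_0$. Given the first $i-1$ links, there are at most $L\delta^{-2}$ choices of $(s_i,s_i')$. Some $v_l$ has coefficient at least $\kappa/2$ in $p(s_i')$, and it does not affect $p$ at the earlier times of the chain. Condition on all the other variables. This determines the earlier conditions and the point $g_{s_i'}^{-1}\Phi(x_{i-1},s_i)$, which must be $L\delta$-close to $(x_i,p(s_i'))$. At most $L$ values of $x_i$ are then possible, each with probability at most $L\delta^q$. The expected number of chains is thus at most
$$L\,\delta^{-k}\,\delta^{(q-2)(k+1)}\leq L\delta<1.$$
This proves the claim, and we fix such a $p$ for each $n$.

\paragraph{Step 3: embedded layers.}
Let $\vartheta_j(x)$ be the least $s$ such that $(x,s)\in S_j$, or $2$ if there is none. Let $\theta_j:\Delta\to[0,2]$ be its convolution with a standard mollifier of radius $\delta$. These functions are tempered, and $\sigma-3\delta\leq\theta_1\leq\dots\leq\theta_{k+1}=2$.

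Let $\mu$ be a tempered smoothing of the function $\min$ on $[0,2]^2$. We take it nondecreasing in each variable, between $\min-\delta$ and $\min$, and equal to $\min$ when its arguments differ by at least $\delta$. For $t\in[0,1]$, put $\theta_0^t=0$ and $\theta_j^t=\mu(\theta_j,t\beta)$ for $j\geq1$. Then
$$0=\theta_0^t\leq\theta_1^t\leq\dots\leq\theta_{k+1}^t=t\beta.$$
We claim that the layer $R_j^t=\{(x,s):x\in\Delta,\ \theta_j^t(x)\leq s\leq\theta_{j+1}^t(x)\}$ contains no pair $a=(x,s)\to b=(x',s')$. For such a pair, one of two cases would hold.

\emph{Case $s\geq\theta_j(x)-\delta$.} Then $(x'',s+\delta)\in S_j$ for some $x''$ within $\delta$ of $x$, and this point is $\preceq a$. So $S_{j+1}$ contains every $c$ with $b\preceq c$. This gives $\theta_{j+1}(x')\leq s'-3\delta$, contradicting $b\in R_j^t$.

\emph{Case $s\geq t\beta(x)-\delta$.} Since $s'\leq t\beta(x')$, we get $\beta(x')-\beta(x)\geq\sigma-\delta$. In particular $|x|>r_2$. So $\Phi(a)=(x,p(s))$ has a neighbourhood of fixed size on which the isotopy is the identity. Then $\Phi(b)=(x',p(s'))$ and $|x-x'|=O(\delta)$. This contradicts the inequality on $\beta$.

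\paragraph{Step 4: pushing across the layers.}
Choose $\delta_1$ very small. Fix a smooth nondecreasing function $\zeta$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. On $\Delta\times D^{q-1}\times[-5,5]$, define
\begin{align*}
e_{j,t}(x,w,z)&=\Psi\bigl(x,\ \delta_1w,\ (1-\zeta(z))\theta_j^t(x)+\zeta(z)\theta_{j+1}^t(x)+\delta_1z\bigr),\\
\hat e_{j,t}(x,w,z)&=\Psi\bigl(x,\ \delta_1w,\ \theta_{j+1}^t(x)+\delta_1z\bigr).
\end{align*}
These are tempered embeddings. Indeed, the arguments of $\Psi$ are tempered embeddings with values $O(\delta_1)$-close to the layer. Two such values whose times differ by at most $2\sigma$ are covered by (\ref{loc}). Otherwise their images are at least $\delta/2$ apart, by Step 3. The two families are also tempered in $t$, and they are $\approx$ a constant because $(g_t)$ is admissible.

Fix $\varphi$, supported in the interior of $\Delta\times D^{q-1}$ and equal to $1$ on $\supp(\beta)\times\{0\}$. Put
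$$h_{j,t}=(\hat e_{j,t}T_\varphi\hat e_{j,t}^{-1})^{-1}(e_{j,t}T_\varphi e_{j,t}^{-1}),\qquad h_t=h_{k,t}\cdots h_{0,t}.$$
We have $h_0=\Id$. The isotopy $(h_t)$ is admissible by (N), and $h_1$ is short by Lemma \ref{l5}.

The map $h_{j,t}$ sends $\Phi(x,\theta_j^t(x))$ to $\Phi(x,\theta_{j+1}^t(x))$. For $x\in\supp(\beta)$, this follows from $T_\varphi(x,0,0)=(x,0,1)$ and $e_{j,t}(x,0,1)=\hat e_{j,t}(x,0,1)$. Over any other $x$, the two embeddings coincide. Since the isotopy is trivial where $\beta\neq1$ and $|y|\leq4$, we obtain
$$h_t(x,0)=\Phi(x,t\beta(x))=g_t(x,p(t\beta(x))).$$
The support of $h_t$ lies in $\bigcup_sg_s(\Delta\times D^q)$. This set misses a fixed neighbourhood of $U$, and it misses $\{|x|>r_3,\ |y|\leq4\}$. In particular the last formula holds for all $x\in D^k$.

\paragraph{Step 5: a neighbourhood of the core.}
We now make three corrections. Each is a tempered isotopy supported in $\{|x|\leq r_4,\ |y|\leq2\}$. So each is admissible, and its endpoint is short by Lemma \ref{l3}. Fix a radial cut-off $\xi(y)$, equal to $1$ near $0$, supported in $\{|y|<2\}$, with $|\nabla\xi|\leq1$.

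First, let $P_t(x,y)=(x,y+\xi(y)p(t\beta(x)))$. Then $k_t=h_t^{-1}g_tP_t$ fixes the core pointwise.

Second, write the normal derivative of $k_t$ along the core in polar form $O_t(x)\exp\Sigma_t(x)$. Both $O$ and $\Sigma$ are tempered, and $\|\Sigma\|_\infty=o(n)$. By Gronwall's inequality, the time-one map of the field $(0,\xi(y)\Sigma_t(x)y)$ is tempered. Follow it by $(x,y)\mapsto(x,O_{t\xi(y)}(x)y)$. This gives a tempered isotopy with the same normal derivative as $k_t$. After composing with its inverse, we have
$$k_t(x,y)=(x+O(L|y|),\ y+O(L|y|^2)).$$

Third, choose $\lambda$ very small. In the coordinates $(x,y/\lambda)$, the difference $k_t-\Id$ is $O(L\lambda)$ in every $C^s$ norm on $\{|y/\lambda|\leq2\}$, jointly in $t$. So $\Id+\xi(y/\lambda)(k_t-\Id)$ is a tempered isotopy. After composing with its inverse, $k_t$ is the identity on a tube of tempered radius about the core. It is still the identity on a fixed neighbourhood of $U$ and on $\{|x|\geq r_4,\ |y|\leq3\}$.

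Finally, take a fixed nonnegative multiple of $y\,\partial_y$, supported in $\{|x|<1,\ |y|<3\}$ and equal to $y\,\partial_y$ on $\{|x|\leq r_4,\ |y|\leq2\}$. In time $o(n)$, its flow expands the tube until it contains the latter set. Conjugating $(k_t)$ by this short map gives $(g_t')$. \qed

\section{Proof of Lemma \ref{l5}}

The map $T_\varphi$ preserves vertical lines. It is therefore a product of boundedly many maps, each supported in disjoint vertical tubes that are as thin as we like. We will bring the images of these tubes under $e$ to a standard position by a short map. This requires two lemmas, proved in the next section, and the \emph{elementary products} of the appendix (Lemma \ref{l9}).

\begin{lemma}\label{l7}
Let $e:B\times[-5,5]\to M$ be a tempered embedding and let $\epsilon$ be very small. Let $c_1,\dots,c_N$ be distinct points of a coset of $30\epsilon\Z^{d-1}$, in a fixed compact subset of the interior of $B$. For every tempered $\lambda<1$, there is a diffeomorphism $\Theta$, supported in the interior of $B\times[-5,5]$, such that $e\Theta e^{-1}$ is short and
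$$\Theta(c_i+y,z)=(c_i+\lambda y,z)\qquad\text{for }y\in[-\epsilon,\epsilon]^{d-1},\ |z|\leq3.$$
\end{lemma}

For $N$ tempered, put $\cI=\bigcup_{i=1}^N[10i-4,10i+4]$.

\begin{lemma}\label{l8}
Let $\gamma:\cI\to M$ be a tempered embedding that is $\approx$ a constant. There is a short $h$ such that $h\gamma(\cI)$ lies in the unit ball of a given chart.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l5}]
Choose $\epsilon$ very small. A partition of unity writes $\varphi$ as a sum of tempered functions $\varphi_c$, $c\in\epsilon\Z^{d-1}$, with $\varphi_c$ supported in $c+[-0.9\epsilon,0.9\epsilon]^{d-1}$. Since $T_{\varphi+\varphi'}=T_\varphi T_{\varphi'}$, we may treat each class modulo $30\epsilon\Z^{d-1}$ separately. So we replace $\varphi$ by $\sum_i\varphi_{c_i}$, with $c_1,\dots,c_N$ as in Lemma \ref{l7}.

Apply Lemma \ref{l8} to $\gamma(10i+z)=e(c_i,z)$, and work in the chart. We straighten the arcs $h\gamma$ as follows. After linear shears, their projection to $\R^{d-1}$ is a tempered embedding, by Lemma \ref{l9}(f). At a tempered scale the projected arcs are graphs. So, by a partition of unity, a tempered function on them extends, away from their ends, to a tempered function on $\R^{d-1}$. One shear therefore makes the last coordinate equal to the parameter $10i+z$ for $|z|\leq\frac72$. Further shears, depending on this coordinate, make the other coordinates zero. Lemma \ref{l9}(c) then corrects the normal derivative. We obtain an elementary product $G$ such that, for $|z|\leq3$ and $|y|$ less than a tempered number,
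$$Ghe(c_i+y,z)=(J_iy+O(L|y|^2),\ 10i+z+O(L|y|)).$$
Here $J_i$ is the identity or the reflection in the first coordinate, according to orientation.

Let $\mathbf e_1$ be the first basis vector. Two shears and a diagonal map give an elementary product $G'$ with
$$G'(y,10i+z)=\Bigl(\frac{y+10i\,\mathbf e_1}{20N},\ z\Bigr)\qquad\text{for }|y|\leq1,\ |z|\leq4.$$
Define $A$ on the tubes $(c_i+[-\epsilon,\epsilon]^{d-1})\times[-3,3]$ by $A(c_i+y,z)=G'(J_iy,10i+z)$. Then $AT_\varphi A^{-1}=T_b$ for a tempered $b$ supported in the unit ball. This map is short by Lemma \ref{l9}(a).

Only now choose $\lambda$ very small. Take $\Theta$ from Lemma \ref{l7}, and put $H(y,z)=(y/\lambda,z)$. By Taylor's formula, on the tubes and in every $C^s$ norm,
$$G'HGhe\Theta=A+O(L\lambda),$$
with $L$ independent of $\lambda$. By Lemma \ref{l9}(b), $G'HG$ agrees with a short map $h'$ on the image of the tubes under $he\Theta$. Cutting off the error gives a diffeomorphism $\eta$, tending to $\Id$ in $C^\infty$, such that $h'he\Theta=\eta A$ on the support of $T_\varphi$. The short map $\eta^{-1}h'h(e\Theta e^{-1})$ thus conjugates $eT_\varphi e^{-1}$ to $T_b$.
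\end{proof}

\section{Proof of Lemmas \ref{l7} and \ref{l8}}

\begin{proof}[Proof of Lemma \ref{l7}]
Fix a field $Z$ on $\R^{d-1}$, supported in $(-2,2)^{d-1}$ and equal to $-y$ on $[-1,1]^{d-1}$. Put $W=\log(1/\lambda)$, and let $K_a$ be the conjugate of $Z^W$ by the translation of vector $5a\mathbf e_1$. For functions $\psi,\psi':\R\to[0,1]$, put
$$b_{\psi,\psi'}(y,z)=(K_{\psi(z)}K_{\psi'(z)}^{-1}(y),z).$$
Suppose that $\psi$ and $\psi'$ are tempered and agree outside $[0,1]$. Then $b_{\psi,\psi'}$ is short in any chart. Indeed, let $\hat Z$ be $Z$ times a fixed cut-off in $z$ equal to $1$ on $[0,1]$. By Lemma \ref{l9}(b), there are short maps $S,S'$ that agree on $\supp(\hat Z)$ with the shears by $5\psi(z)\mathbf e_1$ and $5\psi'(z)\mathbf e_1$. We have $b_{\psi,\psi'}=(S\hat Z^WS^{-1})(S'\hat Z^{-W}S'^{-1})$.

Let $\varpi\geq0$ be a fixed smooth function, supported in $(-1,1)$, whose integer translates sum to $1$. For $0\leq m\leq30$, let $\psi_m(z)$ be the sum of the $\varpi(z-l)$ over the integers $|l|\leq4/\epsilon$ whose residue modulo $30$ lies in $\{0,\dots,m-1\}$. About each $c_i$, in the coordinates $((y-c_i)/\epsilon,z/\epsilon)$, define
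$$\Theta=b_{0,\psi_{30}}=b_{\psi_0,\psi_1}b_{\psi_1,\psi_2}\cdots b_{\psi_{29},\psi_{30}}.$$
Since $K_1$ is the identity on $[-1,1]^{d-1}$, this map contracts the tubes as required. Each of its thirty factors is supported in cubes of side $20\epsilon$ centred on a coset of $30\epsilon\Z^d$. We call these the small cubes.

The images of the small cubes under $e$ have diameter at most $L\epsilon$, which is much less than $\sqrt\epsilon$. We can therefore split the small cubes of one factor into boundedly many classes, each with the following properties. The images lie in the unit ball of one chart, in which $e$ preserves orientation on them. Each image lies in the central half of a cube $Q$, taken from one grid of mesh $\sqrt\epsilon$ with cubes of side $\sqrt\epsilon/2$. Let $b$ be the restriction of the factor to one class, extended by the identity. It suffices to prove that the tempered map $ebe^{-1}$ is short.

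Fix $r\geq1$. On each cube $Q$ that occurs, $e^{-1}$ is defined and tempered. By Lemma \ref{l9}(d), it has the same $r$-jet at the centre of $Q$ as an elementary product $G_Q$, with bounds independent of $Q$ and $\epsilon$. Cut off $G_Q^{-1}e^{-1}-\Id$ inside each $Q$. This gives a diffeomorphism $\eta$ that preserves each $Q$ and satisfies
$$\|\eta-\Id\|_{C^r}\leq L\sqrt\epsilon\to0,\qquad G_Q\,\eta=e^{-1}\text{ on the central half of }Q.$$
By Lemma \ref{l9}(e), a single elementary product agrees on each $Q$ with $G_Q$ followed by a translation in $30\epsilon\Z^d$. Its composition with $\eta e$ translates the small cubes to distinct cubes of their own grid. By Lemma \ref{l9}(e) again, we can then translate them into one vertical column. A diagonal map turns this column into slabs $[-10,10]^{d-1}\times J$, where the intervals $J\subset[0,1]$ have tempered lengths and gaps.

By Lemma \ref{l9}(b), the composition of these elementary products agrees with a short map $h$ on the image of the small cubes under $\eta e$. Thus $(h\eta)\,ebe^{-1}(h\eta)^{-1}$ has the form $b_{\psi,\psi'}$, with $\psi,\psi'$ tempered and equal outside the intervals $J$. It is short by the first paragraph. As $r$ is arbitrary, (S2) shows that $ebe^{-1}$ is short.
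\end{proof}

\begin{proof}[Proof of Lemma \ref{l8}]
By a \emph{curve} we mean a map $\cI\to M$ whose Lipschitz constant is at most a tempered number. Call a curve $c$ \emph{reachable} if, for every tempered $\delta$, there is a short $h$ such that $h\gamma$ is uniformly $\delta$-close to $c$. The image of a reachable curve under a short map is reachable. Let $\mathbb B$ be the unit ball of the chart and $x_0$ its centre. We show that the constant curve $x_0$ is reachable.

\smallskip
\emph{(i) There is a fixed $\eta_0>0$ such that every curve $c'$ that is $\eta_0$-close to a reachable curve $c$ is reachable.}

Fix fields $V_1,\dots,V_m$ that span $TM$, each of the form $\xi(y)V(z)$ in some chart, with $\xi$ a cut-off. By the implicit function theorem,
$$c'(s)=V_m^{a_m(s)}\cdots V_1^{a_1(s)}(c(s)),$$
where the $a_i(s)$ are fixed smooth functions of $(c(s),c'(s))$. So it is enough to treat $c'(s)=V_1^{a(s)}(c(s))$, where $a$ is bounded and has a tempered Lipschitz bound.

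Let $h\gamma$ be $\delta$-close to $c$. Compose $h$ with a cut-off of the shear $(y,z)\mapsto(y-zv,z)$, where $v$ is very small and is given by Lemma \ref{l9}(f). On the part of $h\gamma$ that lies in $\supp(V_1)$, the parameter $s$ is now an $L$-Lipschitz function of $y$, and hence so is $a(s)$. Extend this function to a Lipschitz function on $\R^{d-1}$, and mollify it to a tempered function $b$ with error at most $\delta$. The short map $T_{\xi b}$ sends $h\gamma$ to within $O(\delta)$ of $c'$. This proves (i).

\smallskip
\emph{(ii) Let $g$ be short and $c$ reachable. If a curve $c'$ differs from $c$ only at parameters where both lie in $g^{-1}(\mathbb B)$, then $c'$ is reachable.}

Interpolate linearly in $\mathbb B$ between $gc$ and $gc'$, and apply (i) a bounded number of times.

\smallskip
\emph{(iii) A flow that follows all paths.}

Fix $\eta>0$, small compared with $\eta_0$, the injectivity radius and the size of $\mathbb B$. Fix a finite $\eta$-dense set $\mathcal V$ containing $x_0$. A \emph{code} is a finite sequence $(v_i)$ in $\mathcal V$ with $\dist(v_i,v_{i+1})\leq3\eta$. There is a fixed vector field $X$ such that every code has an orbit segment $\alpha$ with $\dist(\alpha(t),v_{\lfloor t\rfloor})\leq5\eta$.

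It is obtained by suspending a horseshoe. Put a small transversal $[0,1]\times D^{d-2}$ at each point of $\mathcal V$. For each ordered pair $(v,w)$ at distance at most $3\eta$, including $v=w$, choose a strip $J\times D^{d-2}$ in the transversal at $v$ and a box $[0,1]\times D'$ in the transversal at $w$. Take the strips pairwise disjoint, and likewise the boxes. Join each strip to its box by a flow tube that stays near the segment from $v$ to $w$, has transit time $1$, and whose transition map is a product of affine bijections. Since $d\geq3$, the tubes can be made disjoint away from the transversals. Extend the field to $M$. Along any code, the successive preimages of the intervals $J$ are nested and nonempty, which gives the orbit.

\smallskip
\emph{(iv) Conclusion.}

Take a $1$-Lipschitz homotopy from $\gamma$ to $x_0$ as in the definition of $\approx$, of duration $m\eta$, where $m=o(n)$ is an integer. Sampling a track at the times $i\eta$ gives a code $(v_0,\dots,v_m)$ with $v_m=x_0$. Call two codes adjacent if their corresponding terms are $3\eta$-close.

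Cut $\cI$ into intervals of tempered length on which $\gamma$ varies by at most $\eta$. Over each of them, continuity of the homotopy gives a finite chain of adjacent codes joining the codes chosen at its endpoints. After erasing loops, this chain has at most $|\mathcal V|^{m+1}$ terms, and this number is tempered. Subdivide the interval equally among these terms. We obtain intervals $I_j$ of tempered length, each carrying a code.

Extend each code by $m$ copies of $x_0$, and let $\alpha_j$ be an orbit that follows it. Orbits of consecutive intervals are $O(\eta)$-close, and $\alpha_j(0)$ is $O(\eta)$-close to $\gamma(I_j)$. Moreover $\alpha_j([0,m])\subset X^{-m}(\mathbb B)$, and $X^m$ is short.

Cut each $I_j$ into five equal parts. Define $H^0,H^1:\cI\times[0,m]\to M$ as follows.
\begin{itemize}
\item $H^0(s,\cdot)=\alpha_j$ on the three middle parts of $I_j$.
\item $H^1(s,\cdot)=\alpha_{j-1}$ on the first two parts, and $H^1(s,\cdot)=\alpha_j$ on the last two.
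\end{itemize}
Fill the gaps by geodesic interpolation. At the ends of a component of $\cI$, use $\alpha_j$ in place of the missing neighbour. Let $\theta$ be $0$ on the two outer parts of each $I_j$, $m$ on the central part, and affine in between. Consider the curves
$$\gamma(s),\quad H^0(s,0),\quad H^0(s,\theta(s)),\quad H^1(s,\theta(s)),\quad H^1(s,m),\quad x_0.$$
The second and third are related as in (ii), with $g=X^m$, and so are the fourth and fifth. The other consecutive pairs are $O(\eta)$-close, so (i) applies to them. Hence $x_0$ is reachable.
\end{proof}

\appendix

\section{Appendix: elementary products}

A \emph{shear} of $\R^d$ adds to one coordinate a function $b$ of the others, where $b$ is tempered on every ball of tempered radius. A \emph{dilation} multiplies one coordinate $x_j$ by $e^{a(x_i)}$, where $i\neq j$, $a$ is tempered and $\|a\|_\infty=o(n)$. An \emph{elementary product} is a composition of a bounded number of shears and dilations.

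A \emph{grid} of tempered mesh $\epsilon$ is the family of cubes of side $\kappa\epsilon$ centred on a coset of $\epsilon\Z^d$, with $\kappa<1$ fixed. We regard $\R^d$ as a chart of $M$ and put $\mathbf 1=(1,\dots,1)$.

\begin{lemma}\label{l9}
The following hold, with uniform bounds for families in (c) and (d).
\begin{itemize}
\item[(a)] If $b$ is tempered and supported in a fixed compact set, then $T_b$ is short.
\item[(b)] If $G$ is an elementary product, and $P$ and $G(P)$ lie in a fixed bounded set, then $G$ agrees on $P$ with a short map.
\item[(c)] Let $q\geq3$ and let $A$ be a path in $\mathrm{GL}_q^+(\R)$, defined on an interval of bounded length, with $A^{\pm1}$ tempered. Then $A$ is a product of boundedly many paths of elementary matrices and of positive diagonal matrices, all tempered together with their inverses.
\item[(d)] For fixed $r$, the $r$-jet at a point of an orientation-preserving tempered embedding of codimension $0$ is the $r$-jet of an elementary product.
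\item[(e)] Let $Q_1,\dots,Q_N$ be distinct cubes of a grid, in a ball of tempered radius, and let $(G_i)$ be a uniform family of elementary products. For every large enough tempered $\Lambda$, some elementary product equals $G_i+i\Lambda\mathbf 1$ on each $Q_i$. Consequently, if $Q_1',\dots,Q_N'$ is another such family of cubes of the same size, some elementary product translates each $Q_i$ onto $Q_i'$.
\item[(f)] Let $\gamma:\cI\to M$ be a tempered embedding, $C$ a fixed cube of the chart, and $\delta$ a tempered number. There is $v\in\R^{d-1}$, with $|v|\leq\delta$, such that $(y,z)\mapsto y-zv$ is bi-Lipschitz on $\gamma(\cI)\cap C$ with a tempered constant.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\hat E$ be $E$ times a fixed cut-off in $y$ equal to $1$ on the support of $b$. By (\ref{bs}), $T_b=\hat E^WT_{e^{-W}b}\hat E^{-W}$. Take $e^{-W}$ very small, and use (S2) and (S3).

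\smallskip
(b) Conjugate $G$ by a homothety of very small ratio. On fixed bounded sets this homothety agrees with a short map, by (S3). The factors of $G$ remain shears and dilations, with the same $\|a\|_\infty$. All the successive images of $P$ now lie in a ball of very small radius. There, a shear agrees with a map as in (a), after a cut-off and a permutation of the coordinates.

For a dilation, choose a third index $m$ and $W=o(n)$ with $W\geq1+2\|a\|_\infty$. Let $X$ be a fixed field equal to $x_mx_j\partial_j$ on $[-1,1]^d$. Let $S$ be a map as in (a) that realizes the shear $x_m\mapsto x_m+a(x_i)/W$ on $[-\frac12,\frac12]^d$. On our very small ball, $S^{-1}X^WSX^{-W}$ is the dilation.

\smallskip
(c) By Gram--Schmidt, we may assume that $A$ has values in $\mathrm{SO}(q)$. It suffices to write $A$ as a bounded product of paths $\exp\Xi$, with $\Xi$ tempered and bounded. Indeed, Gaussian elimination applies to $\exp(\Xi/m)$ for a large fixed $m$.

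Suppose that $A$ has values in $\mathrm{SO}(q')$ with $q'\geq3$. Its last column is a curve of length at most $L$ in a sphere of dimension at least $2$. By a volume count, it stays at a tempered distance from some point $-p$. The minimal rotation that takes this column to $p$ has a bounded tempered logarithm. Composing with it and with a constant rotation reduces us to $\mathrm{SO}(q'-1)$. Finally, a path of rotations of angle $\theta$ in $\mathrm{SO}(2)$ is the product of the half-turns of $\R^3$ about the axes $(\cos\frac\theta2,\sin\frac\theta2,0)$ and $(1,0,0)$. These also have bounded tempered logarithms.

\smallskip
(d) This is the decomposition into shears and overshears of Anders\'en and Lempert \cite{AL}. Using translations and (c), assume that the jet is based at $0$ and tangent to the identity.

For $m\geq2$, consider the homogeneous polynomial vector fields of degree $m$. Both the kernel and the image of the divergence are irreducible representations of $\mathrm{SL}_d(\R)$. So this space is spanned by finitely many fixed $\mathrm{SL}_d(\R)$-conjugates of $x_2^m\partial_1$ and $x_2^{m-1}x_1\partial_1$. The time-$t$ maps of these two fields change $x_1$ into $x_1+tx_2^m$ and $\exp(tx_2^{m-1})x_1$. For $|t|\leq L$, their germs are those of a shear and a dilation: cut off the exponent at the scale $1/(1+|t|)$. Use these maps to remove the terms of degrees $2,\dots,r$ in turn. At each step, the new coefficients are polynomials in the old ones, so they keep tempered bounds.

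\smallskip
(e) The projections of two cubes along the first axis are either equal or separated by a tempered gap. So a shear of $x_1$, constant on each cube, makes the projections of all the cubes to the $x_1$-axis disjoint, with tempered gaps. Shears depending on $x_1$ then add $i\Lambda$ to the coordinates $x_2,\dots,x_d$ of the $i$-th cube. If $\Lambda$ is large, $x_2$ now determines $i$. One more shear of $x_1$ completes the translation of $Q_i$ by $i\Lambda\mathbf 1$.

Insert identity factors so that all the $G_i$ have the same sequence of types of factors. Conjugate the factors of $G_i$ by the translation $i\Lambda\mathbf 1$. A shear remains a shear, and a dilation becomes a dilation followed by a shear depending on the same variable. If $\Lambda$ is large, all the intermediate images of the $i$-th cube lie within $\Lambda/4$ of $i\Lambda\mathbf 1$. Thus any one coordinate determines $i$. The factors for different $i$ can therefore be glued by cut-offs in a coordinate on which they are allowed to depend.

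For the last assertion, translate both families onto the same cubes $Q_1+i\Lambda\mathbf 1$.

\smallskip
(f) The direction of the chord from $\gamma(s)$ to $\gamma(s')$, in projective space, is an $L$-Lipschitz function of $(s,s')$. Near the diagonal, this follows by writing the difference quotient as an average of $\gamma'$. Hence, for $\delta'$ very small, these directions are covered by $L\delta'^{-2}$ balls of radius $\delta'$. The set of $v$ with $|v|\leq1$ for which the direction $(v,1)$ is $\delta'$-close to one of them has measure at most $L\delta'^{\,d-3}$. Since $d\geq4$, some $v$ with $|v|\leq\min(\delta,1)$ lies outside this set. Projection along $(v,1)$ then multiplies the length of each chord by at least a constant times $\delta'$.
\end{proof}

\end{document}
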